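\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Weak transport inequalities under uniform mixing]{Weak transport inequalities under uniform mixing:\\ the critical logarithmic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Marton's weak transport inequalities, and hence Talagrand's convex distance inequality, hold with a dimension free constant for every $\phi$-mixing sequence with $\phi(k)=O((\log k)^{-a})$ for some $a>1/2$. The mixing rate previously required, by the theorems of Samson and Wintenberger, is $\sum_k\sqrt{\phi(k)}<\infty$. The exponent $1/2$ is optimal: for $a=1/2$ we construct a stationary binary sequence for which even Hoeffding's inequality fails. No stationarity and no assumption on the margins are needed.
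\end{abstract}

\maketitle

\section{Introduction}

Talagrand's convex distance inequality \cite{Tal} controls functions of $n$ independent variables with constants that do not involve $n$. Marton \cite{Mar96} derived it from a comparison between a transport cost and the relative entropy, by an argument that also applies to contracting Markov chains. We ask here how slowly a uniformly mixing sequence may forget its past before these bounds break down.

We use the formulation of Wintenberger \cite{Win}. Let $E$ be a Polish space with a lower semi-continuous metric $d$, let $1\le p\le2$ and $1/p+1/q=1$, and write $P[f]=\int f\,dP$. For probability measures $P,Q$ on $E^n$, set
\[
\tilde W_{p,d}(P,Q)=\sup_{\alpha}\inf_{\pi}\frac{\sum_{j=1}^n\pi[\alpha_j(Y)d(X_j,Y_j)]}{(\sum_{j=1}^nQ[\alpha_j^q])^{1/q}} .
\]
Here the $\alpha_j$ are non-negative measurable functions and $\pi$ runs over all couplings of $X\sim P$ and $Y\sim Q$. The measure $P$ satisfies $\tilde T_{p,d}(C)$, respectively $\tilde T^{(i)}_{p,d}(C)$, if for all $Q$
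\[
\tilde W_{p,d}(P,Q)\le\sqrt{2C\K(Q|P)},\qquad\text{respectively}\qquad \tilde W_{p,d}(Q,P)\le\sqrt{2C\K(Q|P)},
\]
where $\K(Q|P)=Q[\log(dQ/dP)]$. We omit the index $d$ for the Hamming distance $1_{x\ne y}$. This case implies the inequalities for every bounded metric.

The main theorem of \cite{Win} gives both inequalities with a constant proportional to $\|\Gamma(p)\|_p^2\,n^{2/p-1}$, where $\Gamma(p)$ is a matrix of coupling coefficients. For the Hamming distance and $p=2$ it recovers the theorem of Samson \cite{Sam}. In terms of the uniform mixing coefficients
\[
\phi(k)=\sup\big\{|P(B|A)-P(B)|:\ t\ge1,\ A\in\sigma(X_i,\,i\le t),\ P(A)>0,\ B\in\sigma(X_i,\,i\ge t+k)\big\},
\]
these results give a dimension free constant when $\sum_k\sqrt{\phi(k)}<\infty$. To our knowledge no slower rate was known to suffice. For $p=1$, which is the bounded difference inequality, the known rate is $\sum_k\phi(k)<\infty$, see \cite{Rio,CCKR,KR}. Other forms of dependence have been treated through general couplings \cite{Mar03,Pau15}, Dobrushin's condition \cite{Pau14}, regularity of the kernel \cite{CGT1} and finitary codings \cite{CGT2}. These hypotheses are not mixing rates. Slower rates were known for partial sums. Hoeffding's inequality for stationary sums holds under a projective condition \cite{PUW} implied by $\sum_k\phi(k)/\sqrt k<\infty$, and the classical bound on their variance holds when $\sum_j\sqrt{\phi(2^j)}<\infty$, see \cite{Ibr}.

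Our main result, Theorem \ref{th:main}, is that the rate
\begin{equation}\label{eq:rate}
\phi(k)=O\big((\log k)^{-a}\big)\qquad\text{for some }a>1/2
\end{equation}
implies $\tilde T_p(Cn^{2/p-1})$ and $\tilde T^{(i)}_p(Cn^{2/p-1})$ for all $1\le p\le2$, with $C$ independent of $n$. Theorem \ref{th:sharp} shows that for $a=1/2$ this fails for every $p$. The main result also contains Samson's matrix bound, up to a universal factor (Section \ref{sec:sam}). Some limits should be stated. Our constants are not explicit, and our couplings need not be Markov couplings as those of \cite{Win} are. For unbounded metrics we do not supersede \cite{Win}. We do not decide the rates that are $o((\log k)^{-1/2})$ but fail \eqref{eq:rate}.

Coupling the coordinates one at a time costs one mixing coefficient for each lag. We instead cut the trajectory in two, as Ibragimov \cite{Ibr} did for sums, and pay one coefficient for each dyadic scale. This raises two difficulties. First, the law of the trajectory is close to the product of the laws of its two parts only in total variation, and the weights $\alpha$ may be concentrated where the two laws differ. We show that this cannot happen for the extremal functions of a Poincar\'e inequality. Second, adding the losses over the scales would require $a>1$. We show that the losses at a given cut point are martingale increments, so that $L$ scales cost about $\sqrt L$ times the mixing coefficient. This is the origin of the exponent $1/2$.

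Section \ref{sec:prel} contains preliminaries. In Section \ref{sec:wti} we state the main theorem and reduce it to a Poincar\'e inequality, which is proved in Section \ref{sec:poinc}. Section \ref{sec:ex} gives examples, including the one that shows optimality. Section \ref{sec:app} lists the resulting exponential inequalities.

\section{Slopes, convex distance and conditional laws}\label{sec:prel}

In this section $E$ is finite and $I$ is a finite interval of integers.

\subsection{Slopes and convex distance}
For $x,z\in E^I$ let $[x\ne z]=(1_{x_i\ne z_i})_{i\in I}$, and let $|\cdot|$ be the Euclidean norm. A \emph{slope} of a function $f$ on $\Omega\subset E^I$ is a map $\alpha:\Omega\to\R_+^I$ such that
\[
f(x)-f(z)\le\alpha(x)\cdot[x\ne z],\qquad x,z\in\Omega .
\]
We say that $f$ has \emph{unit slope} if it is defined on all of $E^I$ and has a slope with $|\alpha|\le1$. A maximum of functions $z\mapsto b-\gamma\cdot[x\ne z]$, with $\gamma\in\R_+^I$, has a slope given at each point by the vector $\gamma$ of a maximizing term.

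The convex distance to a non-empty set $A$ is
\[
d_A(x)=\min_{\nu}\Big|\int[x\ne z]\,\nu(dz)\Big|=\max_{\gamma\in\R_+^I,\,|\gamma|\le1}\ \min_{z\in A}\gamma\cdot[x\ne z],
\]
where $\nu$ runs over the probability measures on $A$. It has unit slope. If $\alpha$ is a slope of $f$, then
\begin{equation}\label{eq:fd}
f(x)\le\max_Af+|\alpha(x)|\,d_A(x).
\end{equation}

Split the coordinates as $x=(x',x'')$ and let $A_{z'}=\{z'':(z',z'')\in A\}$. Given a probability measure $\nu'$ on $\{z':A_{z'}\neq\emptyset\}$, complete each $z'$ with an optimal measure for $d_{A_{z'}}(x'')$. This gives a measure $\nu$ on $A$ for which $(v',v'')=\int[x\ne z]\,\nu(dz)$ satisfies
\begin{equation}\label{eq:concat}
v'=\int[x'\ne z']\,\nu'(dz'),\qquad |v''|\le\int d_{A_{z'}}(x'')\,\nu'(dz').
\end{equation}
We will also use the entropy inequality $Q[F]\le\K(Q|P)+\log P[e^F]$.

\subsection{A class of mixing measures}\label{sec:class}
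Fix $n$, $a\in(1/2,1]$ and $\eta_0\in(0,1/2]$, and put
\[
\eta(g)=\eta_0(1+\log_2g)^{-a},\qquad g\ge1 .
\]
For a law $P$ on $E^I$, we write $\Omega$ for its support and $\F_t=\sigma(X_{\le t})$. A \emph{prefix} is a value $x'$ of $X_{\le t}$ with positive probability, and $P_{x'}$ is the corresponding conditional law of $X_{>t}$. When only one interval is involved we label it $\{1,\dots,l\}$, with $\F_0$ trivial.

Let $\cP$ be the set of laws on the spaces $E^I$, $I\subset\{1,\dots,n\}$, such that
\[
\|\cL(X_{>t+g}\mid X_{\le t}=x')-\cL(X_{>t+g}\mid X_{\le t}=z')\|_{TV}\le\eta(g)
\]
for all $t$, all $g\ge1$ and all prefixes $x',z'$. The class $\cP$ is stable under $P\mapsto P_{x'}$ and under taking the margin $P_J$ on a subinterval $J$. Let $\sigma\ge1$ be the smallest number such that
\begin{equation}\label{eq:poinc}
\Var_Pf\le\sigma^2P[|\alpha|^2]
\end{equation}
for all $P\in\cP$ and all $f$ with slope $\alpha$ on $\Omega$. It is finite, because
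\begin{equation}\label{eq:triv}
\Var_Pf=\iint(f(x)-f(z))_+^2\,P(dx)P(dz)\le|I|\,P[|\alpha|^2].
\end{equation}
Since $d_A$ vanishes on $A$, we have $P[d_A]^2\le(1-P(A))P[d_A^2]$. Hence
\begin{equation}\label{eq:dA2}
P(A)\,P[d_A^2]\le\sigma^2,\qquad P\in\cP .
\end{equation}

The next lemma is the John--Nirenberg inequality.

\begin{lemma}\label{lem:JN}
If an adapted sequence satisfies $|M_t-M_{t-1}|\le b$ and $Q[|M_l-M_t|\mid\F_t]\le b$ for all $t$, then $Q(|M_l-M_0|>5bj)\le2^{-j}$ for all integers $j\ge1$.
\end{lemma}
\begin{proof}
Stop each time $M$ has moved by more than $4b$ since the previous stop. Each move is at most $5b$. The increment between two stopping times has conditional absolute mean at most $2b$, so each further stop has conditional probability at most $1/2$.
\end{proof}

Put $\omega=1+3\sqrt{\eta_0}\,\sigma$, so that $\omega\le4\sigma$.

\begin{lemma}\label{lem:past}
Let $P\in\cP$, let $f$ have unit slope $\alpha$, and let $M_t=P[f|\F_t]$. For $x,z\in\Omega$,
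\begin{equation}\label{eq:past}
M_t(x)-M_t(z)\le2\sum_{i\le t}P[\alpha_i|\F_t](x)\,1_{x_i\ne z_i}+\omega .
\end{equation}
Consequently $|M_t-M_{t-1}|\le3\omega$, and $P[\exp(|f-P[f]|/(C\sigma))]\le2$ for a universal $C$. If $u$ is a function of the coordinates after $t$ with unit slope, then $|P_{x'}[u]-P_{z'}[u]|\le\omega$ for all prefixes $x',z'$ of length $t$.
\end{lemma}
\begin{proof}
Let $x',z'$ be the prefixes of $x,z$. Couple $Y\sim P_{x'}$ and $Y'\sim P_{z'}$ so that they agree after time $t+1$ on an event $G$ of probability at least $1-\eta_0$. By \eqref{eq:poinc}, $f(x',Y)$ and $f(z',Y')$ have variance at most $\sigma^2$. So conditioning on $G$ changes each of their means by at most $\sigma\sqrt{2\eta_0}$. On $G$ their difference is at most $\sum_{i\le t}\alpha_i(x',Y)1_{x_i\ne z_i}+1$. This proves \eqref{eq:past}, and with it the bound on the increments and the last assertion. The exponential moment follows from Lemma \ref{lem:JN}, since $\Var(f|\F_t)\le\sigma^2$.
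\end{proof}

\section{Weak transport inequalities}\label{sec:wti}

\subsection{The main result}

\begin{thm}\label{th:main}
For every $a>1/2$ there is a constant $C_a$ with the following property. Let $E$ be a Polish space and $P$ a probability measure on $E^n$ such that, for some $m\ge1$,
\begin{equation}\label{eq:hyp}
\phi(k)\le\big(\log(1+k/m)\big)^{-a},\qquad k\ge1 .
\end{equation}
Then $P$ satisfies $\tilde T_p(C_a\,m\,n^{2/p-1})$ and $\tilde T_p^{(i)}(C_a\,m\,n^{2/p-1})$ for all $1\le p\le2$.
\end{thm}

\begin{rmk}
Condition \eqref{eq:hyp} is void for $k\le m$. A sequence satisfying \eqref{eq:rate} satisfies \eqref{eq:hyp} with any smaller exponent, for some $m$ independent of $n$. The linear dependence on $m$ is optimal, as one sees by repeating each term of a sequence of independent signs $m$ times.
\end{rmk}

The theorem follows from two statements about the class $\cP$ of Section \ref{sec:class}.

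\begin{prop}\label{pr:transport}
Every $P\in\cP$ satisfies $\tilde T_2(C\sigma^2)$ and $\tilde T_2^{(i)}(C\sigma^2)$, with $C$ universal.
\end{prop}

\begin{prop}\label{pr:poinc}
For $a\in(1/2,1]$ there are $\eta_0$ and $\sigma_0$, depending only on $a$, such that $\sigma\le\sigma_0$ for all $n$ and all finite $E$.
\end{prop}

For a single measure on $\R^n$, the convex Poincar\'e inequality gives a weak transport inequality with a quadratic-linear cost \cite{AS}. The quadratic cost in Proposition \ref{pr:transport} comes from the mixing property and from the stability of $\cP$ under conditioning.

\begin{proof}[Proof of Theorem \ref{th:main}]
Since $(\sum_jQ[\alpha_j^2])^{1/2}\le n^{1/p-1/2}(\sum_jQ[\alpha_j^q])^{1/q}$, it is enough to treat $p=2$.

Assume first that $E$ is finite. Fix $1/2<a'<\min(a,1)$ and take $\eta_0$ from Proposition \ref{pr:poinc} for $a'$. As in \cite{Pau15}, group the coordinates in blocks of length $b=\lceil Rm\rceil$, padding the last block with constants. For $R=R(a)$ large enough,
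\[
2\phi(gb+1)\le2(\log(1+Rg))^{-a}\le\eta_0(1+\log_2g)^{-a'},\qquad g\ge1 .
\]
The law of the sequence of blocks is then in $\cP$, with alphabet $E^b$ and exponent $a'$. By the two propositions it satisfies both inequalities with a constant depending only on $a$. Given $\alpha$, assign to each block the sum of the $\alpha_j$ over that block. This does not decrease the cost, and it multiplies $|\alpha|^2$ by at most $b$. The finite case follows.

In general, take a refining sequence of finite measurable partitions of $E$ that separates points. Let $\xi_r(x)$ be the vector of the cells of $x\in E^n$ in the $r$-th partition. Applying $\xi_r$ increases neither $\phi$ nor the entropy. Let $(\nu,\mu)$ be $(P,Q)$ or $(Q,P)$, and let $\mu[|\alpha|^2]=1$. Apply the finite case with the weight $\mu[\alpha|\xi_r]$, and then draw $X$ and $Y$ independently inside their cells. We obtain couplings $\pi_r$ of $\nu$ and $\mu$ with
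\[
\pi_r\big[\alpha(Y)\cdot[\xi_{r_0}(X)\ne\xi_{r_0}(Y)]\big]\le\sqrt{2C_am\K(Q|P)},\qquad r\ge r_0 .
\]
A subsequence converges weakly to a coupling $\pi$. As the margins are fixed, the convergence extends to integrands $u(X)v(Y)$ with $u$ bounded measurable and $v$ integrable. The integrand above is a finite sum of such products. Let $r\to\infty$ and then $r_0\to\infty$.
\end{proof}

In the rest of this section $C$ denotes universal constants.

\subsection{From the Poincar\'e inequality to the convex distance}

\begin{lemma}\label{lem:lower}
For $P\in\cP$ and $\emptyset\neq A\subset\Omega$, we have $P[d_A^2]\le C\sigma^2(1+\log(1/P(A)))$.
\end{lemma}
\begin{proof}
The function $\chi(h)=(h+16)^{1/2}-(h+16)^{1/4}$ is positive, increasing and concave on $[0,\infty)$. There is a universal $h_0\ge6$ such that
\begin{equation}\label{eq:chi}
\chi(h)-\sqrt2\,\chi(h/2+\log4h)\ge1,\qquad h\ge h_0 .
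\end{equation}
Let $c$ be the least constant such that $P[d_A^2]^{1/2}\le c\,\chi(\log(1/P(A)))$ for all $P\in\cP$ and all $A$. We show that $c\le C\sigma$.

Let $P(A)=e^{-h}$ with $h\ge h_0$. Put $Q=P(\cdot|A)$ and $p_t=P(A|\F_t)$, so that $Q$ has density $e^hp_t$ on $\F_t$. Let $t\ge1$ be the first index with $Q(p_t\ge e^{-h/2})\ge1/2$. Since $Q(p_{t-1}\le e^{-h-2})\le e^{-2}$, the pigeonhole principle gives $b\in[0,h/2]$ and $b'\in[h/2,h+2]$ such that the events
\[
\{e^{-b-1}<p_t\le e^{-b}\}\qquad\text{and}\qquad\{e^{-b'-1}<p_{t-1}\le e^{-b'}\}
\]
both have $Q$-probability at least $1/(4h)$. With $\bar h=h+\log4h$, their $P$-probabilities are at least $e^{b-\bar h}$ and $e^{b'-\bar h}$.

Apply \eqref{eq:concat} at time $t$, with $\nu'$ optimal for the distance from $x'$ to the first event. This gives a vector $v(x)$ with
\[
P[|v_{\le t}|^2]^{1/2}\le c\chi(\bar h-b),\qquad P[|v_{>t}|^2]^{1/2}\le c\chi(b+1)+5\sigma .
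\]
The second bound uses Minkowski's inequality and the fact that, for $u=d_{A_{z'}}$, Lemma \ref{lem:past} and \eqref{eq:poinc} give
\[
P_{x'}[u^2]^{1/2}\le P_{x'}[u]+\sigma\le P_{z'}[u^2]^{1/2}+5\sigma .
\]
The same construction at time $t-1$ gives the same bounds with $b'$. Mix the two measures on $A$ with weights $\lambda$ and $1-\lambda$, where $\lambda b+(1-\lambda)b'=h/2$. Bound the $t$-th coordinate by $1$ and use the concavity of $\chi$ on the coordinates before and after $t$. We get
\begin{equation}\label{eq:rec1}
P[d_A^2]^{1/2}\le\sqrt2\,c\,\chi(h/2+\log4h)+9\sigma .
\end{equation}

Suppose $c>0$ and take a sequence of pairs $(P,A)$ approaching equality in the definition of $c$. Since $d_A\le\sqrt n$, the values of $h$ stay bounded, and we may assume that they converge. If the limit is at most $h_0$, then $c\le C\sigma$ by \eqref{eq:dA2}. Otherwise \eqref{eq:chi} and \eqref{eq:rec1} give $c\le9\sigma$.
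\end{proof}

\begin{lemma}\label{lem:upper}
For $P\in\cP$ and $P(A)\ge1/2$, we have $P[\exp(d_A^2/(C\sigma^2))]\le2$.
\end{lemma}
\begin{proof}
For $Q\ll P$, let $H_t$ be the relative entropy of the conditional law of $X_t$ given $\F_{t-1}$ under $Q$, with respect to the one under $P$. It is $\F_{t-1}$-measurable, and $\K(Q|P)=Q[\sum_tH_t]$. Let $\cQ_h(P)$ be the set of $Q$ with $\sum_tH_t\le h$ $Q$-almost surely. Let $U(h)$ be the supremum of $Q[d_A^2]^{1/2}$ over $P\in\cP$, $P(A)\ge1/2$ and $Q\in\cQ_h(P)$. If $u\ge0$ has unit slope, then \eqref{eq:fd} gives
\begin{equation}\label{eq:u}
u\le2P[u]+d_{\{u\le2P[u]\}},\qquad\text{so}\qquad Q[u^2]^{1/2}\le2P[u]+U(h)\quad\text{for }Q\in\cQ_h(P).
\end{equation}

First, $U(1)\le C\sigma$. Indeed, let $M_t=P[d_A|\F_t]$ and $Q\in\cQ_1(P)$. Lemma \ref{lem:past} and the entropy inequality for the conditional laws give $Q[|M_l-M_t|\mid\F_t]\le C\sigma$. We conclude with Lemma \ref{lem:JN} and \eqref{eq:dA2}.

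Now let $Q\in\cQ_{2h}(P)$. Let $\tau$ be the first $t$ with $H_1+\dots+H_t>h$, or the last index if there is none. Then $\{\tau=t\}\in\F_{t-1}$. Let $Q'\in\cQ_h(P)$ use the transitions of $Q$ before $\tau$ and those of $P$ from $\tau$ on. By Doob's inequality, the set
\[
A'=\{z\in\Omega:P(A|\F_t)(z)\ge1/4\text{ for all }t\}
\]
has $P(A')\ge1/3$. Let $\rho(x)$ be the convex distance from $x_{<\tau}$ to the projection of $A'$ on the same coordinates. It has the same law under $Q$ and $Q'$, and $\rho\le d_{A'}$. So $Q[\rho^2]^{1/2}\le U(h)+C\sigma$ by \eqref{eq:u} and \eqref{eq:dA2}.

Take an optimal measure for $\rho(x)$, and extend each point of its support by one coordinate to a prefix $z'$ of an element of $A'$. Then $P_{z'}(A_{z'})\ge1/4$. With $x'=x_{\le\tau}$, Lemma \ref{lem:past} and \eqref{eq:dA2} give $P_{x'}[d_{A_{z'}}]\le6\sigma$. Since $Q_{x'}\in\cQ_h(P_{x'})$, we have $Q_{x'}[d_{A_{z'}}^2]^{1/2}\le U(h)+C\sigma$. By \eqref{eq:concat},
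\[
U(2h)^2\le2(U(h)+C\sigma)^2+1 .
\]
Iterating gives $U(h)\le C\sigma\sqrt h$ for $h\ge1$.

Finally let $B=\{d_A\ge y\}$ have probability $e^{-h}$, and let $Q=P(\cdot|B)$. Switch to the transitions of $P$ as soon as the sum of the $H_t$ would exceed $2h+1$. This gives $Q'\in\cQ_{2h+1}(P)$, and $Q'(B)\ge1/2$ by Markov's inequality. Hence $y^2\le2U(2h+1)^2\le C\sigma^2(1+h)$, which is the required tail bound.
\end{proof}

\begin{cor}\label{cor:tal}
For $P\in\cP$ and $\emptyset\ne A\subset\Omega$,
\begin{align}
P[\exp(d_A^2/(C\sigma^2))]&\le3/P(A),\label{eq:T1}\\
P[1_{A^c}\exp(d_A^2/(C\sigma^2))]&\le6P(A^c)\qquad\text{if }P(A)\ge1/2.\label{eq:T2}
\end{align}
\end{cor}
\begin{proof}
By \eqref{eq:u} and Lemma \ref{lem:upper}, for all large enough $C$ and all $u\ge0$ with unit slope,
\begin{equation}\label{eq:usq}
P[\exp(u^2/(C\sigma^2))]\le2\exp(8P[u]^2/(C\sigma^2)).
\end{equation}
Together with Lemma \ref{lem:lower} this gives \eqref{eq:T1}.

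For \eqref{eq:T2}, let $\tau\ge1$ be the first $t$ with $P(A^c|\F_t)>1/2$. It is finite on $A^c$, and $P(\tau<\infty)\le2P(A^c)$. When $\tau$ is finite, we can change the last coordinate of $x'=x_{\le\tau}$ to get a prefix $z'$ with $P_{z'}(A_{z'})\ge1/2$. Then $d_A(x',\cdot)\le u:=1+d_{A_{z'}}$ and $P_{x'}[u]\le7\sigma$. Apply \eqref{eq:usq} to $P_{x'}$.
\end{proof}

\subsection{The dual form: proof of Proposition \ref{pr:transport}}
Let $H=\K(Q|P)<\infty$, let $(\mu,\nu)$ be $(Q,P)$ or $(P,Q)$, and let $\mu[|\alpha|^2]=1$. By Kantorovich duality we must prove
\begin{equation}\label{eq:dual}
\mu[f]-\nu[u]\le C\sigma\sqrt H,\qquad\text{where }f(y)=\min_{x\in\Omega}\{u(x)+\alpha(y)\cdot[x\ne y]\},
\end{equation}
for every $u:\Omega\to\R$. We have
\begin{equation}\label{eq:pair}
f\le u\qquad\text{and}\qquad f\le t+|\alpha|\,d_{\{u\le t\}}\quad\text{for }t\ge\min u .
\end{equation}
Let $F(t)=P(u\le t)$. The Cauchy--Schwarz inequality, the entropy inequality and \eqref{eq:T1} give
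\begin{equation}\label{eq:defect}
\mu[(f-t)_+]\le C\sigma\sqrt{H+\log(3/F(t))}.
\end{equation}
Take $t=u(x)$ and integrate against $\nu(dx)$. Since $P[F(u)^{-1/2}]\le2$, we have $\nu[\log(1/F(u))]\le2H+2$. Hence $\mu[f]-\nu[u]\le C\sigma\sqrt{1+H}$. We may therefore assume that $H$ is less than a small universal constant.

Let $D=dQ/dP$, $\eps=P(D<1/2)$ and $\psi=(1-d\nu/d\mu)_+$. From $H=P[D\log D-D+1]$ we get
\begin{equation}\label{eq:small}
\eps+\mu[\psi^2]+\mu[1_{D>2}\log D]\le CH .
\end{equation}
In particular we may assume $\eps\le1/4$. For $k\ge3$ choose non-decreasing quantiles $t_k$ with $\mu(f>t_k)\le2^{-k}\le\mu(f\ge t_k)$. Write
\[
\mu[f]-\nu[u]=\int_\R\Delta(t)\,dt,\qquad\Delta(t)=\mu(f>t)-\nu(u>t).
\]

\emph{The range $t<t_3$.} Let $\xi=(t_3-u)_+$. Since $f\le u$,
\[
\int_{-\infty}^{t_3}\Delta=\nu[\xi]-\mu[(t_3-f)_+]\le\nu[\xi]-\mu[\xi].
\]
We have $\mu[(f-t)_+]\ge(t_3-t)/8$, so \eqref{eq:defect} gives $P(\xi\ge y)\le C\exp(-y^2/(C\sigma^2))$. Hence $\log P[e^{\lambda(\xi-P[\xi])}]\le C\sigma^2\lambda^2$ for all real $\lambda$. The entropy inequality then gives $|Q[\xi]-P[\xi]|\le C\sigma\sqrt H$.

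\emph{The range $t\ge t_3$.} Consider those $k\ge3$ for which $\Delta$ is positive somewhere on $[t_k,t_{k+1})$, and let $s_k$ be the first such point. The set $S_k=\{u>s_k\}$ has $\nu(S_k)\le2^{-k}$, so $P(S_k)\le2^{1-k}+\eps\le1/2$.

Order $\Omega$ by decreasing values of $f$. Let $2^{-k-2}\mu_k$ be the part of $\mu$ that lies between the cumulative masses $2^{-k-2}$ and $2^{-k-1}$, splitting atoms if necessary. Then $\mu_k$ is a probability measure on $\{f\ge t_{k+1}\}\subset S_k$, and $\sum_k2^{-k-2}\mu_k\le\mu$. As $d\mu_k/dP\le2^{k+2}\max(1,D)$, the entropy inequality and \eqref{eq:T2} give
\[
\mu_k[d_{S_k^c}^2]\le C\sigma^2(1+e_k),\qquad e_k=\mu_k[1_{D>2}\log D]+\log_+(2^k\eps).
\]
With $a_k=\mu_k[|\alpha|^2]^{1/2}$, it follows from \eqref{eq:pair} that $t_{k+1}-s_k\le C\sigma a_k\sqrt{1+e_k}$. On $[t_k,t_{k+1})$ we have
\[
\Delta(t)\le(\mu-\nu)(f>t)\le\mu[\psi1_{f>t_k}]=:2^{-k}m_k,\qquad m_k\le1 .
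\]
Now $\sum_k2^{-k}a_k^2\le4$, and $\sum_k2^{-k}e_k\le CH$ by \eqref{eq:small}. Hardy's inequality for the decreasing rearrangement of $\psi$ gives $\sum_k2^{-k}m_k^2\le C\mu[\psi^2]\le CH$. Therefore
\[
\int_{t_3}^\infty\Delta\le C\sigma\sum_k2^{-k}a_km_k\sqrt{1+e_k}\le C\sigma\Big(\sum_k2^{-k}(m_k^2+e_k)\Big)^{1/2}\le C\sigma\sqrt H .
\]
This proves \eqref{eq:dual}. \qed

\section{The dimension free Poincar\'e inequality}\label{sec:poinc}

We prove Proposition \ref{pr:poinc} by contradiction, assuming that $\eta_0$ is small and $\sigma$ is large. Then $\omega/\sigma=1/\sigma+3\sqrt{\eta_0}$ is small. Since $a>1/2$, we can fix $s\in(1/2,1)$ with
\begin{equation}\label{eq:s}
s/2+as^2>1 .
\end{equation}
Put $r=8/(1-s)$ and $\theta=1/30$. In this section $C$ denotes constants that depend only on $a$ and $s$.

Call a vector $c=(c_i)_{i\in I}$ \emph{admissible} for $P\in\cP$ if
\[
\Var_Pf\le\sigma^2P\Big[\sum_ic_i\alpha_i^2\Big]
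\]
for every $f$ with slope $\alpha$ on $\Omega$. The constant vector $1$ is admissible. By \eqref{eq:triv}, so is the constant vector $\theta$ when $|I|\le\theta\sigma^2$. We will build an admissible vector that is small on average, which will contradict the minimality of $\sigma$.

\subsection{Rare sets and extremal functions}
The conditional probability of a rare set has to pass through many orders of magnitude before the set is entered. Each of these stages offers a way to avoid the set, so leaving it is cheap.

\begin{lemma}\label{lem:rare}
For each $\eps>0$ there is $p_0=p_0(\eps)\in(0,1/2)$ with the following property. If $3\omega\le\eps p_0\sigma$, $P\in\cP$ and $P(S)\le p_0$, then $P(d_{\Omega\setminus S}\ge\eps\sigma)\le P(S)/2$.
\end{lemma}
\begin{proof}
Take an integer $N>2^{16}\eps^{-2}$, and put $p_0=8^{-N}$ and $b_j=8^jp_0$ for $0\le j\le N$. Let $u=\min(1,d_{\Omega\setminus S}/(\eps\sigma))$, and suppose that $P(u=1)>P(S)/2$. The function $\eps\sigma u$ has a unit slope $\alpha$ that vanishes on $\Omega\setminus S$. The martingale $M_t=P[u|\F_t]$ has $M_0\le P(S)\le p_0$, and its increments are at most $p_0$ by Lemma \ref{lem:past}.

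Let $\tau_j$ be the first $t$ with $M_t\ge b_j$. It is finite on $\{u=1\}$, and $M_{\tau_j}\le2b_j$. By optional stopping,
\begin{equation}\label{eq:stage}
\frac{P(S)}{4b_j}\le P(\tau_j<\infty)\le\frac{P(S)}{b_j}.
\end{equation}
If $\tau_j(x)<\infty$, let $A_j(x)$ be the set of $z\in\Omega$ that agree with $x$ up to $\tau_j$ and satisfy $M_t(z)\le4b_j$ for all $t\ge\tau_j$. Its conditional probability given $\F_{\tau_j}$ is at least $1/2$. By \eqref{eq:dA2}, $D_j(x)=d_{A_j(x)}(x)$ satisfies
\[
P[D_j^21_{\tau_j<\infty}]\le2\sigma^2P(S)/b_j .
\]

Let $j<N$, $t=\tau_{j+1}(x)<\infty$ and $z\in A_j(x)$. Then $M_t(x)-M_t(z)\ge4b_j$. Since $\omega\le b_j\eps\sigma$, \eqref{eq:past} gives $b_j\eps\sigma\le\bar\alpha\cdot[x\ne z]$, where $\bar\alpha_i=P[\alpha_i|\F_t](x)1_{\tau_j<i\le t}$. Hence $b_j\eps\sigma\le|\bar\alpha|D_j(x)$. Put $W_j=\sum_{\tau_j<i\le\tau_{j+1}}\alpha_i^2$. As $\alpha$ vanishes outside $S$, the Cauchy--Schwarz inequality yields
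\[
(b_j\eps\sigma)^2\le P(S|\F_{\tau_{j+1}})\,P[W_j|\F_{\tau_{j+1}}]\,D_j^2\qquad\text{on }\{\tau_{j+1}<\infty\}.
\]
Take cube roots, integrate and apply H\"older's inequality:
\[
(b_j\eps\sigma)^2P(\tau_{j+1}<\infty)^3\le2\sigma^2P(S)^2P[W_j]/b_j .
\]
With \eqref{eq:stage} this gives $P[W_j]\ge2^{-16}\eps^2P(S)$ for every $j<N$. But $\sum_jW_j\le1_S$ on $\Omega$, which contradicts the choice of $N$.
\end{proof}

Let $c\ge\theta$ be a vector that is \emph{not} admissible for $P\in\cP$, and write $\|\alpha\|^2=\sum_ic_i\alpha_i^2$. By compactness there is an \emph{extremal pair} $(f,\alpha)$ on $\Omega$. It maximizes $V=\Var_Pf$ among the functions $f$ with slope $\alpha$ such that $P[f]=0$ and $P[\|\alpha\|^2]=1$. We have $\sigma^2<V\le\sigma^2/\theta$. For $\Lambda\ge2$ define the Lipschitz truncation
\begin{equation}\label{eq:trunc}
f_\Lambda(z)=\max\big\{f(x)-\alpha(x)\cdot[x\ne z]:\ x\in\Omega,\ \|\alpha(x)\|\le\Lambda\big\},\qquad z\in E^I .
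\end{equation}
It has a slope $\gamma$ on $E^I$ with $\|\gamma\|\le\Lambda$. On $\Omega$ we have $f_2\le f_\Lambda\le f$. Where $\|\alpha\|\le\Lambda$ we have $f_\Lambda=f$, and we may take $\gamma=\alpha$.

\begin{lemma}\label{lem:reg}
If $\omega/\sigma$ is small enough, depending only on $r$, then every extremal pair satisfies $P[|f/\sigma|^r]+P[\|\alpha\|^r]\le C$.
\end{lemma}
\begin{proof}
The function $f_2$ has a slope of Euclidean norm at most $2/\sqrt\theta$, and it equals $f$ with probability at least $3/4$. By Lemma \ref{lem:past}, $P[|f_2|^r]\le C\sigma^r$. As $f\ge f_2$, it remains to bound the finite quantities $N_f=P[f_+^r]^{1/r}/\sigma$ and $N_\alpha=P[\|\alpha\|^r]^{1/r}$.

By maximality, $\Var_Pf_\Lambda\le V\,P[\min(\|\alpha\|,\Lambda)^2]$. Therefore
\[
V\,P[(\|\alpha\|^2-\Lambda^2)_+]\le V-\Var_Pf_\Lambda\le2P[f(f-f_\Lambda)]\le2P\big[(f_++|f_2|)^21_{\|\alpha\|>\Lambda}\big].
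\]
Integrate against $\Lambda^{r-3}d\Lambda$ on $[2,\infty)$ and use H\"older's inequality. We obtain $N_\alpha^r\le C+C(1+N_f)^2N_\alpha^{r-2}$, so
\begin{equation}\label{eq:Na}
N_\alpha\le C(1+N_f).
\end{equation}

For the converse we use a good-$\lambda$ argument in the manner of Burkholder and Gundy, see \cite{Bur}. Let $(1+\lambda)^r=3/2$. For $y\ge\sqrt{V/p_0(\eps)}$, Lemma \ref{lem:rare} applies to $S=\{f>y\}$. With \eqref{eq:fd} it gives
\[
P(f>(1+\lambda)y)\le\tfrac12P(f>y)+P(\eps\sigma|\alpha|>\lambda y).
\]
Integrating against $ry^{r-1}dy$ yields $N_f\le Cp_0(\eps)^{-1/2}+C\eps N_\alpha$, with $C$ independent of $\eps$. Choose $\eps$ small and combine this with \eqref{eq:Na}.
\end{proof}

From now on $\omega/\sigma$ is as small as Lemma \ref{lem:reg} requires.

\subsection{Cutting trajectories}
Let $I$ be the union of consecutive intervals $A,G_1,Z,G_2,B$, in this order, with $A\neq\emptyset$ and $|G_1|=|G_2|=g\ge1$. The intervals $Z$ and $B$ may be empty. Put $A'=I\setminus A$ and $G=G_1\cup G_2$. For $P\in\cP$ on $E^I$, let
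\begin{equation}\label{eq:beta}
\beta=P\big[\|\cL(X_B|X_A,X_Z)-\cL(X_B|X_Z)\|_{TV}\big].
\end{equation}
The integrand is at most $\eta(g)$, because of the gap $G_2$.

\begin{lemma}\label{lem:cut}
There is a constant $C_1$, depending only on $s$, with the following property. Let $c\ge\theta$ be a vector on $I$ whose restrictions are admissible for $P_A$ and for $P_{A'}$. If $\delta\ge\beta+\eta(g)^2$, then
\[
c'=c+C_1\delta^s+\delta^{-4}(1_Z+g1_G)
\]
is admissible for $P$.
\end{lemma}
\begin{proof}
We may assume $C_1\ge1$ and $C_1\delta^s\le1$, since otherwise $c'\ge1$. Suppose that $c'$ is not admissible. Let $\|\cdot\|$ be the norm defined by $c'$, and let $(f,\alpha)$ be an extremal pair, with variance $V>\sigma^2$. The constants $C$ below do not depend on $C_1$.

Put $\Lambda=2\delta^{-4/r}$, so that $\Lambda^2\delta=4\delta^s$. Besides $f_\Lambda$, consider its penalized version
\[
v(z)=\max\big\{f(x)-\delta\sigma\|\alpha(x)\|^2-\alpha(x)\cdot[x\ne z]:\ x\in\Omega,\ \|\alpha(x)\|\le\Lambda\big\}.
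\]
It has the slope $\gamma(z)=\alpha(x)$, where $x$ is a maximizer. The function $\Theta=(f_\Lambda-v)/(\delta\sigma)$ satisfies
\begin{equation}\label{eq:Theta}
\|\gamma\|^2\le\Theta\le\Lambda^2\ \text{ on }E^I,\qquad\Theta\le\|\alpha\|^2\ \text{ on }\Omega .
\end{equation}
For the first inequality, use the maximizer for $v(z)$ in \eqref{eq:trunc}. For the last one, take $x=z$ when $\|\alpha(z)\|\le\Lambda$.

\emph{Step 1: comparison with the product.} Let $\tilde P=P_A\otimes P_{A'}$. Let $F=\Psi(f_\Lambda,v)$, where $\Psi:\R^2\to[0,1]$ has Lipschitz constant at most $C/(\sigma\Lambda\delta)$. We claim that
\begin{equation}\label{eq:comp}
|P[F]-\tilde P[F]|\le C\delta .
\end{equation}
By the choice of $c'$, the slopes of $f_\Lambda$ and $v$ have $\ell^1$-norm at most $\sqrt2\Lambda\delta^2$ on $G$, and Euclidean norm at most $\Lambda\delta^2$ on $Z$. Freezing the coordinates in $G$ therefore changes $F$ by at most $C\delta$. So we may regard $F$ as a function of $(x,z,y)\in E^A\times E^Z\times E^B$, and we must compare its integrals against
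\[
P(dx)P(dz|x)P(dy|x,z)\qquad\text{and}\qquad P(dx)P(dz)P(dy|z).
\]
Replacing $P(dy|x,z)$ by $P(dy|z)$ costs at most $\beta$. The difference that remains is
\[
\int P(dx)\int\big(P(dz|x)-P(dz)\big)\int P(dy|z)\,F(x,z,y).
\]
Both $\|P(dz|x)-P(dz)\|_{TV}$ and $\|P(dy|z)-P(dy)\|_{TV}$ are at most $\eta(g)$. So replacing $P(dy|z)$ by $P(dy)$ here costs at most $2\eta(g)^2$. Now fix $x$ and $y$. By \eqref{eq:poinc} and Lemma \ref{lem:past}, the function $v(x,\cdot,y)$ is within $C\sigma\Lambda\delta^2$ of one and the same constant in $L^1(P(dz|x))$ and in $L^1(P(dz))$. The same holds for $f_\Lambda$. The integral in $z$ is thus at most $C\delta$ in absolute value, which proves \eqref{eq:comp}.

\emph{Step 2: the slope.} Apply \eqref{eq:comp} to $\Theta/\Lambda^2$. With \eqref{eq:Theta} we get $\tilde P[\|\gamma\|^2]\le1+C\delta^s$. Let $\tilde V=\Var_{\tilde P}v$. The Efron--Stein inequality for the two factors of $\tilde P$ gives both $\tilde V\le\sigma^2\tilde P[\sum_ic_i\gamma_i^2]$ and $\tilde V\le\sigma^2\tilde P[|\gamma|^2]$. Hence
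\begin{equation}\label{eq:up}
(1+C_1\delta^s)\tilde V\le\sigma^2\tilde P[\|\gamma\|^2]\le\sigma^2(1+C\delta^s).
\end{equation}

\emph{Step 3: the variance.} Let $\bar v$ be $v$ truncated to $[-\sigma\Lambda,\sigma\Lambda]$. On the event $\{\|\alpha\|\le\Lambda,\ |f|\le\sigma\Lambda\}$ we have $|f-\bar v|\le\sigma\Lambda^2\delta$. By Lemma \ref{lem:reg}, the complement has probability at most $C\delta^4$, and $P[f^4]\le C\sigma^4$. Therefore $P[(f-\bar v)^2]^{1/2}\le C\sigma\delta^s$, and $V\le\Var_P\bar v+C\sigma^2\delta^s$. Applying \eqref{eq:comp} to $(1+\bar v/(\sigma\Lambda))/2$ and to $(\bar v/(\sigma\Lambda))^2$ gives $\Var_P\bar v\le\Var_{\tilde P}\bar v+C\sigma^2\Lambda^2\delta$. Truncation does not increase the variance, so $V\le\tilde V+C\sigma^2\delta^s$. With \eqref{eq:up},
\[
1<\frac V{\sigma^2}\le\frac{1+C\delta^s}{1+C_1\delta^s}+C\delta^s .
\]
Since $C_1\delta^s\le1$, this is impossible for $C_1\ge3C$.
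\end{proof}

The next lemma bounds the coefficients \eqref{eq:beta} at one cut point over many scales together.

\begin{lemma}\label{lem:budget}
Let $P\in\cP$ and $t+g\le y_1<y_1'\le y_2<y_2'\le\cdots$. Let $\beta_j$ be given by \eqref{eq:beta} with $Z=(t+g,y_j]$, $B=(y_j+g,y_j']$ and any interval $A=A_j$ ending at $t$. Then
\[
\sum_j\big(\beta_j-4\eta(g)^2\big)_+^2\le C\eta(g)^{2s}.
\]
\end{lemma}
\begin{proof}
Write $\eta=\eta(g)$. By convexity, $\beta_j$ can only increase if $X_A$ is replaced by $X_{\le t}$, so we make this replacement. Let $\mu$ be the law of $(X_{\le t},X_{>t+g})$, let $\nu$ be the product of its two margins, and let $\lambda=(\mu+\nu)/2$. On $\mathcal G_y=\sigma(X_{\le t},X_{(t+g,y]})$ write $\mu=(1+R_y)\lambda$ and $\nu=(1-R_y)\lambda$. Then $(R_y)$ is a $\lambda$-martingale with $|R_y|\le1$ and $\lambda[|R_y|]\le\|\mu-\nu\|_{TV}\le\eta$.

Put $\Delta_j=R_{y_j'}-R_{y_j}$. The conditional laws of $\mu$ and $\nu$ given $\mathcal G_{y_j}$, restricted to $\mathcal G_{y_j'}$, are at total variation distance
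\[
\lambda[|\Delta_j|\mid\mathcal G_{y_j}]\,/\,(1-R_{y_j}^2).
\]
This bounds the integrand of $\beta_j$, and we use it on $\{R_{y_j}\le1/2\}$. The complementary event has $\mu$-probability at most $4\eta$, and there the integrand is at most $\eta$. Hence $\beta_j\le2\lambda[|\Delta_j|]+4\eta^2$. By Minkowski's inequality and Burkholder's square function inequality in $L^{1/s}$, see \cite{Bur},
\[
\Big(\sum_j\lambda[|\Delta_j|]^2\Big)^{1/2}\le\lambda\Big[\Big(\sum_j\Delta_j^2\Big)^{1/2}\Big]\le C\max_y\lambda[|R_y|^{1/s}]^s\le C\eta^s .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{pr:poinc}}
As $\sigma>1$, there are $P\in\cP$ on some $E^{I_0}$ and a function $f$ with slope $\alpha$ such that $P[|\alpha|^2]=1$ and $\Var_Pf>\sigma^2/2$. Define the positive weights
\[
w_i=\sum_{j\in I_0}\frac{P[\alpha_j^2]}{(1+|i-j|)^2},\qquad w(J)=\sum_{i\in J}w_i .
\]
Then $w_i\ge P[\alpha_i^2]$, $w(I_0)\le3$ and
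\begin{equation}\label{eq:smooth}
w_{t+i}\le(1+i)^2w_t,\qquad i\ge0 .
\end{equation}
To reach a contradiction it suffices to find an admissible vector $c$ for $P$ with $\sum_iw_ic_i\le1/2$.

For an interval $I\subset I_0$, let $\ell(I)$ be the largest integer $\ell\ge0$ such that the sites $i\in I$ with $w_i\le2^{-\ell}w(I)$ have total weight at least $\theta w(I)$. By maximality,
\begin{equation}\label{eq:heavy}
w\big(\{i\in I:w_i>2^{-\ell(I)-1}w(I)\}\big)>(1-\theta)w(I).
\end{equation}
Let $L_0$ be a large power of $2$, depending only on $a$ and $s$. Call $I$ \emph{terminal} if $\ell(I)<L_0$. Starting from $I_0$, we cut every non-terminal interval in two, until all the pieces are terminal.

\emph{Step 1: the choice of a cut.} Let $I$ be non-terminal, and let $L=L(I)\ge L_0$ be the power of $2$ with $L\le\ell(I)<2L$. Put
\[
g=2^{L/8},\qquad\zeta=L^{-10},\qquad\rho_t=w(\{i\in I:i\le t\})/w(I).
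\]
Let $T_0$ be the set of $t\in I$ with $w_t\le2^{-L}w(I)$ and $\theta/4\le\rho_t\le1-\theta/4$. Its weight is at least $(\theta/2-2^{-L})w(I)$. Divide $[0,1)$ into cells of length $\zeta$. For $t\in T_0$, let $t'$ be the last element of $T_0$ such that $\rho_{t'}$ lies in the cell of $\rho_t$. Let
\[
T(I)=\{t\in T_0:\rho_{t'}-\rho_t\ge\zeta^2\}.
\]
In each cell this discards a weight of at most $(\zeta^2+2^{-L})w(I)$. So $w(T(I))\ge\theta w(I)/4$ if $L_0$ is large.

By \eqref{eq:smooth}, the $g$ sites that follow an element of $T_0$ have total weight at most $4g^32^{-L}w(I)$. For large $L_0$ this is less than $\min(\zeta^2,\theta/4)\,w(I)$. Hence every $t\in T(I)$ satisfies $t+g<t'$ and $t'+g<\max I$. It therefore defines a decomposition of $I$ as in Lemma \ref{lem:cut}, with
\[
G_1=(t,t+g],\qquad Z=(t+g,t'],\qquad G_2=(t',t'+g].
\]
We have $w(Z)\le\zeta w(I)$ and $g\,w(G)\le8\cdot2^{-L/2}w(I)$. Let $\beta(t,I)$ be the coefficient \eqref{eq:beta}, and put $e(t,I)=(\beta(t,I)-4\eta(g)^2)_+$.

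We cut $I$ just after a site $t\in T(I)$ that minimizes $e(t,I)$. Both pieces have weight at most $(1-\theta/4)w(I)$. Given admissible vectors on the two pieces, we glue them by Lemma \ref{lem:cut} with $\delta=\beta(t,I)+\eta(g)^2+L^{-2}$. Then $\delta\le e(t,I)+CL^{-2a}$ and $\delta^{-4}\le L^8$. So the gluing increases $\sum_{i\in I}w_ic_i$ by at most
\begin{equation}\label{eq:cost}
C\sum_{t\in T(I)}w_t\,e(t,I)^s+CL^{-2as}w(I).
\end{equation}

\emph{Step 2: the total cost of the cuts.} Let $\cI_L$ be the family of intervals that are cut and have $L(I)=L$. The intervals of the construction that contain a given site $i$ are nested, and their weights decrease geometrically. So at most $CL$ of them satisfy $w_i>2^{-2L}w(I)$. By \eqref{eq:heavy},
\begin{equation}\label{eq:count}
\sum_{I\in\cI_L}w(I)\le2\sum_iw_i\,\#\{I\in\cI_L:\ i\in I,\ w_i>2^{-2L}w(I)\}\le CL .
\end{equation}

Now fix $t$ and consider the nested intervals $I\in\cI_L$ with $t\in T(I)$. They all use the same $g$ and $\zeta$. Write $t'_I$ for the site $t'$ defined in $I$. If $J\subset I$ are two of them and $w(J)\le\zeta^2w(I)$, then $\max J<t'_I$, because $w([t,t'_I])>\zeta^2w(I)$. So these intervals can be divided into at most $C\log L$ families, within each of which the ranges $(t'_I,\max I]$ are disjoint. Lemma \ref{lem:budget} gives
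\begin{equation}\label{eq:squares}
\sum_{I\in\cI_L:\ t\in T(I)}e(t,I)^2\le CL^{-2as}\log L .
\end{equation}
By H\"older's inequality, \eqref{eq:count} and \eqref{eq:squares}, the sum of \eqref{eq:cost} over $I\in\cI_L$ is at most
\[
CL^{1-s/2}(L^{-2as}\log L)^{s/2}+CL^{1-2as}\le CL^{1-s/2-as^2}\log L .
\]
By \eqref{eq:s} this is summable over the powers of $2$. We fix $L_0$ so large that all the cuts together cost at most $1/5$.

\emph{Step 3: terminal intervals.} Let $I$ be terminal and let $N=2^{L_0}$. The set $H=\{i\in I:w_i>w(I)/N\}$ has at most $N$ elements, and $w(I\setminus H)\le\theta w(I)$ by \eqref{eq:heavy}. Choose $\delta>0$ and then an integer $R$ such that
\[
2N(C_1\delta^s+\delta^{-4}/R)\le\theta .
\]
We now require $2\eta_0\le\delta$ and $\theta\sigma^2\ge4R+1$. Like the earlier requirement on $\omega/\sigma$, these involve thresholds that depend only on $a$.

For each $h\in H$ with $h+2R\in I$, choose $t\in[h,h+2R-2]$ with $w_{t+1}+w_{t+2}\le w(I)/R$. If $h-2R-1\in I$, choose such a $t$ in $[h-2R-1,h-3]$ as well. Cut $I$ just after all these sites, of which there are at most $2N$. The pieces that meet $H$ have length at most $4R+1$, and we give them the admissible vector $\theta$. We give the other pieces the vector $1$. At this point $\sum_{i\in I}w_ic_i\le2\theta w(I)$.

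Glue the pieces from right to left by Lemma \ref{lem:cut}, with $g=1$, $Z=\emptyset$ and the $\delta$ just chosen. This is allowed because $\beta+\eta(1)^2\le2\eta_0\le\delta$. Each gluing costs at most $(C_1\delta^s+\delta^{-4}/R)w(I)$. We obtain a vector $c\ge\theta$, admissible for $P_I$, with $\sum_{i\in I}w_ic_i\le3\theta w(I)$.

The terminal intervals partition $I_0$. Gluing them as in Step 1 gives an admissible vector for $P$ with $\sum_iw_ic_i\le9\theta+1/5=1/2$. This is the desired contradiction. \qed

\section{Examples}\label{sec:ex}

\subsection{Optimality of the exponent}

\begin{thm}\label{th:sharp}
There is a strictly stationary sequence $(X_t)$ with values in $\{-1,1\}$ and a constant $c>0$ such that $\phi(k)\le(\log(1+k))^{-1/2}$ for all $k\ge1$ and
\[
\Var(X_1+\dots+X_n)\ge c\,n(\log\log n)^2
\]
for all large $n$. Consequently, for no $p\in[1,2]$ and no $C$ does the law of $(X_1,\dots,X_n)$ satisfy $\tilde T_p(Cn^{2/p-1})$ for all $n$. The same is true of $\tilde T_p^{(i)}(Cn^{2/p-1})$.
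\end{thm}
\begin{proof}
Let $(\xi_t)_{t\in\mathbb Z}$ be independent standard Gaussian variables. For a small $\eps>0$ put
\[
m_t=\eps\sum_{j\ge1}j^{-1}2^{-j/2}\,\mathrm{sign}(\xi_t+\xi_{t-1}+\dots+\xi_{t-2^j+1}),
\]
so that $|m_t|\le1/2$. Given $\xi$, let the $X_t$ be independent signs with means $m_t$. This sequence is strictly stationary.

Take two values of $\xi_{\le0}$ and a common value of $\xi_{>0}$. For $t\ge1$ only the terms with $2^j>t$ can differ, so the two means satisfy $|m_t-m_t'|\le C\eps/(\sqrt t\log(1+t))$. The relative entropy of the two conditional laws of $X_{\ge k}$ is at most
\[
C\sum_{t\ge k}(m_t-m_t')^2\le C\eps^2/\log(1+k).
\]
Apply Pinsker's inequality and integrate over $\xi_{>0}$. Since $X_{\le0}$ and $X_{\ge k}$ are conditionally independent given $\xi_{\le0}$, we get $\phi(k)\le C\eps(\log(1+k))^{-1/2}$. This is the stated bound if $\eps$ is small.

For $1\le t\le n$,
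\[
\mathbb E\Big[X_t\sum_{i=1}^n\xi_i\Big]=\eps\sqrt{2/\pi}\,\sum_{j\ge1}j^{-1}\min(1,t2^{-j}).
\]
So the covariance of $\sum_{t\le n}X_t$ and $\sum_{i\le n}\xi_i$ is at least $c\,n\log\log n$, and the variance bound follows from the Cauchy--Schwarz inequality.

Finally, taking $\alpha_j=1$ shows that either transport inequality implies $Q[\sum_tX_t]-P[\sum_tX_t]\le2\sqrt{2Cn\K(Q|P)}$ for all $Q$. Letting $Q$ tend to $P$ along exponential tilts gives $\Var(\sum_tX_t)\le4Cn$, which fails for large $n$.
\end{proof}

\subsection{Sequences with a bounded mixing matrix}\label{sec:sam}
Samson's matrix $\Gamma$, which is the matrix $\tilde\Gamma(2)$ of \cite{Win}, is triangular with unit diagonal. For $j>i$ its entries are
\[
\gamma_{j,i}=\sup_{x_{\le i},\,y_i}\|\cL(X_{\ge j}|x_{<i},x_i)-\cL(X_{\ge j}|x_{<i},y_i)\|_{TV}^{1/2}.
\]
Fix $t$ and $k$ with $t+k\le n$, and let $v=(\gamma_{t+k,i}1_{i\le t})_i$. Revealing $X_1,\dots,X_t$ one at a time shows that $\|\cL(X_{\ge t+k}|X_{\le t})-\cL(X_{\ge t+k})\|_{TV}\le|v|^2$. As $\gamma_{j,i}$ is non-increasing in $j$, we have $(\Gamma v)_j\ge|v|^2$ for $t<j\le t+k$. Thus $k|v|^4\le\|\Gamma\|_2^2|v|^2$, and
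\[
\phi(k)\le\|\Gamma\|_2^2/k .
\]
So \eqref{eq:hyp} holds with $a=1$ and $m=\|\Gamma\|_2^2$, and Theorem \ref{th:main} returns the constant $\|\Gamma\|_2^2$ of \cite{Sam,Win} up to a universal factor. The computation also shows that $\|\Gamma\|_2$ cannot stay bounded in $n$ unless $\phi(k)=O(1/k)$.

\subsection{Time series driven by mixing innovations}
Let $\xi=(\xi_1,\dots,\xi_n)$ satisfy \eqref{eq:hyp} with $a>1/2$. Let $X_k=\Psi_k(\xi)$, $1\le k\le n$, take values in a space with any lower semi-continuous metric $d$. Suppose that
\[
d(\Psi_k(x),\Psi_k(y))\le\sum_i\gamma_{k,i}1_{x_i\ne y_i}
\]
for a non-negative matrix $\Gamma=(\gamma_{k,i})$. Then the law $P$ of $X$ satisfies $\tilde T_{p,d}$ and $\tilde T^{(i)}_{p,d}$ with constant $C_am\|\Gamma\|_p^2n^{2/p-1}$. Indeed, a measure $Q\ll P$ lifts to the measure with density $(dQ/dP)\circ\Psi$, which has the same entropy, and Theorem \ref{th:main} applies with the weight $\Gamma^{T}(\alpha\circ\Psi)$. This covers stable ARMA recursions whose innovations are bounded and mix at the rate \eqref{eq:rate}. The process $X$ itself need not be mixing.

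\section{Applications to exponential inequalities}\label{sec:app}

The standard consequences of the weak transport inequalities, see \cite{Mar96,Sam,Win}, now hold at a logarithmic mixing rate.

\begin{cor}
Let $P$ satisfy \eqref{eq:hyp} with $a>1/2$, and let $C=C_am$ and $t>0$.
\begin{enumerate}
\item For every measurable set $A$ with $P(A)>0$, we have $P[\exp(d_A^2/(4C))]\le1/P(A)$.
\item If $E=[0,1]$ and $f$ is convex and $1$-Lipschitz for the Euclidean norm, then
\[
P(|f-P[f]|\ge t)\le2e^{-t^2/(2C)}.
\]
\item Let $Z=\sup_{h\in\mathcal H}\sum_ih(X_i)$, where $\mathcal H$ is a countable class of measurable functions with values in $[0,1]$. Then
\[
P(Z\ge P[Z]+t)\le\exp\Big(-\frac{t^2}{2C(P[Z]+t)}\Big),\qquad P(Z\le P[Z]-t)\le\exp\Big(-\frac{t^2}{2C\,P[Z]}\Big).
\]
\end{enumerate}
\end{cor}
\begin{proof}
The first assertion holds for every measure that satisfies $\tilde T_2(C)$ and $\tilde T_2^{(i)}(C)$, see \cite{Mar96} and \cite[Section 3.2]{Win}. If $f$ has slope $\alpha$, the two inequalities give
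\[
Q[f]-P[f]\le\sqrt{2C\,Q[|\alpha|^2]\,\K(Q|P)},\qquad P[f]-Q[f]\le\sqrt{2C\,P[|\alpha|^2]\,\K(Q|P)}.
\]
Take for $Q$ the measure $P$ conditioned on the event under study. In the second assertion, the absolute values of the coordinates of a subgradient form a unit slope. In the third we may assume that $\mathcal H$ is finite. Then $\alpha_i(x)=h(x_i)$, with $h$ a maximizer at $x$, is a slope of $Z$ with $|\alpha|^2\le Z$.
\end{proof}

Each of the three assertions forces $\Var(X_1+\dots+X_n)=O(n)$ for a binary sequence. By Theorem \ref{th:sharp}, none of them extends to $a=1/2$.

\end{document}
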